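# Partially hyperbolic diffeomorphisms on spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $S^7$ carries a partially hyperbolic diffeomorphism, which solves a problem of Gogolev, Ontaneda and Rodriguez Hertz. More precisely, $S^n$ carries one if and only if $n\equiv 3 \pmod 4$ and $n\ge 7$. Every closed manifold of dimension at least 11 with two pointwise independent vector fields also carries one. The examples preserve volume, are $C^0$-close to the identity, and can be made stably ergodic.

## 1. Introduction

Let $M$ be a closed connected $n$-manifold with a smooth positive density $\mu$. A diffeomorphism $f$ is *partially hyperbolic* if there are a continuous invariant splitting $TM=E^s\oplus E^c\oplus E^u$ into nonzero bundles and an integer $\ell\geq 1$ such that
$$|Df^\ell v^s|<\min\{1,|Df^\ell v^c|\}\le \max\{1,|Df^\ell v^c|\}<|Df^\ell v^u|$$
for all unit vectors $v^*\in E^*$ at a common point. It is *absolutely* partially hyperbolic if the three rates are separated by constants independent of the point.

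### Previous results

Deciding which manifolds carry such diffeomorphisms is a basic problem of the subject [Wi]. Burago and Ivanov [BI] proved that $S^3$ does not.

Gogolev, Ontaneda and Rodriguez Hertz [GOR] gave the first simply connected examples: in each dimension $n\ge6$, some simply connected manifold carries an ergodic volume-preserving partially hyperbolic diffeomorphism. Their method uses torus bundles over 4-manifolds and a base map acting nontrivially on cohomology. They state the case of $S^7$ as an open problem. Gogolev [Go] obtained further manifolds by blow-ups and connected sums of known examples.

To my knowledge, no sphere was known to carry a partially hyperbolic diffeomorphism, and no condition on the tangent bundle alone was known to be sufficient.

### New results

**Theorem A.** *Suppose that one of the following holds:*

1. *$n\ge 11$ and $M$ has two pointwise linearly independent vector fields;*
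2. *$M$ has seven pointwise linearly independent vector fields;*
3. *$M$ is a product of two closed orientable 3-manifolds.*

*Then $M$ carries a $C^\infty$, $\mu$-preserving, absolutely partially hyperbolic diffeomorphism with $\dim E^s=\dim E^u=1$. It can be chosen isotopic to the identity and arbitrarily $C^0$-close to it.*

In our examples $E^s$ and $E^u$ are orientable. Thus for $n\ge 11$, two independent vector fields are **necessary and sufficient** for the existence of a partially hyperbolic diffeomorphism whose stable and unstable bundles are orientable line bundles.

**Corollary B.** *The sphere $S^n$ carries a partially hyperbolic diffeomorphism if and only if $n\equiv3\pmod 4$ and $n\ge7$.*

*Proof.* The sphere $S^7$ is parallelizable, and every $S^{4k+3}$ has three independent vector fields. So Theorem A gives existence. If $n$ is even, $TS^n$ has no proper nonzero subbundle. If $n\equiv1\pmod 4$, it has no subbundle of rank between $2$ and $n-2$ [St, §27]. In both cases it is not a sum of three nonzero bundles. The case $n=3$ is excluded by [BI]. ∎

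**Corollary C.** *Every nontrivial compact simply connected Lie group other than $SU(2)$ carries a partially hyperbolic diffeomorphism. Every torus $\mathbb T^n$, $n\ge6$, carries one isotopic to the identity.*

*Proof.* These manifolds are parallelizable. They have dimension at least seven, except for $S^3\times S^3$ and $\mathbb T^3\times\mathbb T^3$. ∎

Stable ergodicity is $C^1$-dense among $C^2$ volume-preserving partially hyperbolic diffeomorphisms of a closed connected manifold [ACW, Theorem A]. This gives the following.

**Corollary D.** *Every manifold in Theorem A, in particular $S^7$, carries a stably ergodic partially hyperbolic $C^2$ diffeomorphism.*

We do not settle the other question of [GOR], about simply connected 5-manifolds, and we do not claim that the bound 11 is optimal.

### The method

The starting point is an idea of Bonatti, Gogolev and Potrie [BGP]. They degenerate a metric until a Dehn twist becomes almost an isometry, while the hyperbolicity of a geodesic flow is kept. Partial hyperbolicity of the composition then reduces to transversality. This principle was formalized in [BGHP].

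We use the idea twice, with no Anosov flow. We construct two degenerate metrics $g_1,g_2$ such that the *identity map* $(M,g_1)\to(M,g_2)$ stretches one direction by $\rho^2$, stretches another by $\rho^{-2}$, and distorts the remaining directions by at most $\rho$. We then construct diffeomorphisms $h_j$, bounded in $g_j$ independently of $\rho$, which put the extreme directions in transverse position. For large $\rho$, the map $h_1\circ h_2$ is partially hyperbolic.

The pattern of rates comes from the Borel–Smale automorphism of a product of two Heisenberg groups [Sm]. The maps $h_j$ are built from volume-preserving variants of Nash's spirals [Na]. The rescaling in §3.1 is the usual nilpotent approximation of sub-Riemannian geometry.

## 2. A criterion for partial hyperbolicity

From now on $n\ge6$, $m=n-2$, and all objects are smooth unless stated otherwise. For a 2-form $B$ on a Euclidean space $(H,q)$, let $|B|_q$ be the maximum of $B(v,w)$ over unit vectors.

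A *datum* $(a,b,U,S,q)$ consists of 1-forms $a,b$ and vector fields $U,S$ with
$$a(U)=b(S)=1,\qquad a(S)=b(U)=0,$$
together with a metric $q$ on $H=\ker a\cap\ker b$. Extend $q$ to $TM$ by projecting along $U$ and $S$. For $K>0$ put
$$g_K=K^2q+K^4(a^2+b^2).$$

**Proposition 2.1.** *For every $\Lambda\ge1$ there is $C=C(M,\mu,\Lambda)\geq 1$ with the following property. Suppose that a datum satisfies, at every point,*
$$\big|da|_H\big|_q\le\Lambda,\qquad \Lambda^{-1}\le\big|db|_H\big|_q\le\Lambda .$$
*Then for every sufficiently large $K$ there is a $\mu$-preserving diffeomorphism $h$, isotopic to the identity, such that everywhere*
$$\|Dh^{\pm1}\|_{g_K}\le C,\qquad d_{g_K}(h(x),x)\le C,\qquad |b(Dh^{\pm1}U)|\ge C^{-1}.$$

The threshold for $K$ depends on the datum, but $C$ does not. We prove the proposition in §3.

**Definition 2.2.** Let $\alpha,\sigma$ be pointwise independent 1-forms. Put $H=\ker\alpha\cap\ker\sigma$, $A=d\alpha|_H$ and $B=d\sigma|_H$. We call $(\alpha,\sigma)$ a *$(\Lambda,\eta)$-pair* if $H$ has a metric $q$ such that at every point:

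- $|A|_q\le\Lambda$ and $\Lambda^{-1}\le|B|_q\le\Lambda$;
- there are unit vectors $v,w\in H$ with $A(v,w)\ge\Lambda^{-1}$, $|B(v,\cdot)|_q\le\eta$ and $|B(w,\cdot)|_q\le\eta$.

The vectors $v,w$ need not depend continuously on the point.

**Theorem 2.3.** *Suppose there is $\Lambda\geq 1$ such that $M$ has a $(\Lambda,\eta)$-pair for every $\eta\in(0,1)$. Then the conclusion of Theorem A holds.*

We use the standard cone criterion (see [BDV, Appendix B]). Suppose that $Df$ maps a continuous field of closed cones around a line field into its interior, apart from zero. Then there is a continuous invariant splitting $E\oplus L$, where $L$ is a line field inside the cones and $E$ meets the cones only at zero.

**Lemma 2.4.** *Let $\theta$ be a unit 1-form on $(M,g)$, let $D\ge1$, and let $0<\delta<1/(8D^3)$. Suppose that a diffeomorphism $f$ satisfies*
$$Df_x=N(v_x\otimes\theta_x+R_x),\qquad |v_x|\le D,\quad|\theta(v_x)|\ge D^{-1},\quad\|R_x\|\le\delta,$$
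*where $N>0$ and $v_x\in T_{f(x)}M$. Then there is a continuous invariant splitting $TM=E\oplus L$, with $L$ a line field transverse to $\ker\theta$, such that at every point*
$$\|Df|_E\|\le3D^2\delta N,\qquad \|Df|_L\|\ge N/(8D^3).$$

*Proof.* Let $\mathcal C=\{w:|\theta(w)|\ge2D\delta|w|\}$. For $w\in\mathcal C$,
$$|\theta(Df\,w)|\ge \frac{N}{2D}|\theta(w)|,\qquad |Df\,w|\le2DN|\theta(w)|.$$
Hence $Df$ maps $\mathcal C$ into the strictly narrower cone $\mathcal C'=\{|\theta(w)|\ge|w|/(4D^2)\}$. The cone criterion gives a splitting with $L\subset\mathcal C'$ and $E\cap\mathcal C=0$. The first displayed inequality gives the bound on $L$. On $E$ we have $|Df\,w|\le N(2D^2\delta+\delta)|w|$. ∎

*Proof of Theorem 2.3.* Let $C$ be the constant of Proposition 2.1 for $2\Lambda$. Take $\rho>1$ large in terms of $C$, and put $\eta=\rho^{-4}$. Choose a $(\Lambda,\eta)$-pair $(\alpha,\sigma)$ with metric $q$, and vector fields $U,S$ dual to $\alpha,\sigma$.

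**Two metrics on $H$.** Regard $B$ as a $q$-skew endomorphism. For $\lambda\in\{\eta,1\}$ define
$$q_\lambda(v,w)=q\big((B^*B+\lambda^2)^{1/2}v,w\big).$$
The normal form of a skew endomorphism gives
$$|B|_{q_\lambda}=\frac{|B|_q}{(|B|_q^2+\lambda^2)^{1/2}}\in\Big[\frac1{2\Lambda},1\Big].$$
Since $q_\lambda\ge\lambda q$, we have $|\lambda A|_{q_\lambda}\le\Lambda$. For the vectors in Definition 2.2, Cauchy–Schwarz gives
$$q_\lambda(v,v)\le(|Bv|_q^2+\lambda^2)^{1/2}\le2\lambda,$$
and likewise for $w$. Hence $|\lambda A|_{q_\lambda}\ge1/(2\Lambda)$. Finally, comparing eigenvalues gives
$$\eta\, q_1\le q_\eta\le q_1. \tag{1}$$

**Two diffeomorphisms.** Take $K$ large. Apply Proposition 2.1 to $(\alpha,\sigma,U,S,q_1)$ at scale $K$, and to $(\sigma,\eta\alpha,S,\eta^{-1}U,q_\eta)$ at scale $\rho K$. We obtain diffeomorphisms $h_1,h_2$. Denote the corresponding metrics by
$$g_1=K^2q_1+K^4(\alpha^2+\sigma^2),\qquad g_2=\rho^2K^2q_\eta+K^4(\rho^{-4}\alpha^2+\rho^4\sigma^2).$$
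Put
$$\sigma_1=K^2\sigma,\quad U_1=K^{-2}U,\qquad \alpha_2=\rho^{-2}K^2\alpha,\quad S_2=\rho^{-2}K^{-2}S.$$
Objects with index $j$ have unit length for $g_j$. The proposition gives
$$\|Dh_j^{\pm1}\|_{g_j}\le C,\qquad|\sigma_1(Dh_1^{\pm1}U_1)|\ge C^{-1},\qquad|\alpha_2(Dh_2^{\pm1}S_2)|\ge C^{-1}. \tag{2}$$

Let $J:(TM,g_1)\to(TM,g_2)$ be the identity. By (1),
$$J=\rho^2S_2\otimes\sigma_1+Q,\qquad J^{-1}=\rho^2U_1\otimes\alpha_2+Q',\qquad\|Q\|,\|Q'\|\le\rho .$$

**The composition.** Let $f=h_1\circ h_2$. In the metric $g_1$,
$$Df=Dh_1\,J^{-1}Dh_2\,J=\rho^4(v\otimes\sigma_1+R),\qquad v=\alpha_2(Dh_2S_2)\,Dh_1U_1 .$$
In the metric $g_2$,
$$Df^{-1}=Dh_2^{-1}J\,Dh_1^{-1}J^{-1}=\rho^4(v'\otimes\alpha_2+R'),\qquad v'=\sigma_1(Dh_1^{-1}U_1)\,Dh_2^{-1}S_2 .$$
Here $\|R\|,\|R'\|\le3C^2/\rho$. By (2), Lemma 2.4 applies to both maps, with $D=C^2$, $N=\rho^4$ and $\delta=3C^2/\rho$. We may assume that
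$$9C^6\rho^3<\gamma:=\rho^{7/2}<\rho^4/(8C^6).$$

We obtain invariant splittings $E^{cs}\oplus E^u$ and $E^{cu}\oplus E^s$, where $E^u$ and $E^s$ are orientable line fields. In $g_1$, the map $Df$ expands $E^u$ by more than $\gamma$ and has norm less than $\gamma$ on $E^{cs}$. In $g_2$, the same holds for $Df^{-1}$, $E^s$ and $E^{cu}$.

The two metrics are equivalent, since $M$ is compact. Comparing growth rates gives $E^s\subset E^{cs}$ and $E^u\subset E^{cu}$. So $TM=E^s\oplus E^c\oplus E^u$ with $E^c=E^{cs}\cap E^{cu}$. For large $\ell$, all unit vectors in these bundles satisfy
$$|Df^\ell v^s|<\gamma^{-\ell}<|Df^\ell v^c|<\gamma^{\ell}<|Df^\ell v^u|.$$

The map $f$ preserves $\mu$ and is isotopic to the identity. With $\rho$ and the pair fixed, both $g_1$ and $g_2$ exceed any given metric once $K$ is large. The displacement bounds therefore make $f$ arbitrarily $C^0$-close to the identity. ∎

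## 3. Proof of Proposition 2.1

Suppose the proposition fails for some $\Lambda$. Then for every integer $i\geq 1$ there is a datum for which the conclusion with $C=i$ fails for arbitrarily large $K$. We choose such a value $K_i$ below. We then construct $h$ for all large $i$, with a constant independent of $i$. This is a contradiction.

### 3.1. Uniform charts

Fix $i$ and $p\in M$. Choose coordinates $(y_1,\dots,y_m,u,s)$ centered at $p$ such that $U=\partial_u$ throughout the chart. We also require that at $p$ the vectors $\partial_{y_j}$ form a $q$-orthonormal basis of $H$, and $\partial_s=S$. Put
$$A_{jk}=da_p(\partial_{y_j},\partial_{y_k}),\qquad B_{jk}=db_p(\partial_{y_j},\partial_{y_k}).$$
These numbers are bounded by $\Lambda$ in absolute value. Choose the basis so that $B_{12}\ge\Lambda^{-1}$.

Give $y_j,dy_j$ weight one, and $u,s,du,ds$ weight two. Then $a=du+\sum c_{jk}y_j\,dy_k$ up to terms of weight at least three. Replacing $u$ by $u+\frac12\sum c_{jk}y_jy_k$ replaces $c_{jk}$ by $\frac12A_{jk}$. Make the analogous change of $s$ for $b$. These changes preserve $U=\partial_u$.

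Now pass to the coordinates $(Ky,K^2u,K^2s)$, and replace $a,b,U$ by $K^2a,K^2b,K^{-2}U$, keeping all the names. This does not change $b(Dh^{\pm1}U)$. On the unit coordinate ball we have $U=\partial_u$ and
$$\begin{aligned}
a&=du+\tfrac12\textstyle\sum A_{jk}y_j\,dy_k+o(1),& g_K&=\textstyle\sum dy_j^2+a^2+b^2+o(1),\\
b&=ds+\tfrac12\textstyle\sum B_{jk}y_j\,dy_k+o(1),&\mu&=\mathrm{const}\cdot(1+o(1))\,|dy\,du\,ds| .
\end{aligned}\tag{3}$$
For fixed $i$, the errors are $O(1/K)$ in every $C^r$ norm. They are uniform in $p$, because the unscaled charts can be obtained from a finite atlas of flow boxes by linear and quadratic changes lying in a compact family. Choose $K_i$ so that the errors are at most $1/i$ in $C^i$.

Let $\mathcal M$ be the disjoint union of the resulting Riemannian manifolds. Call the rescaled charts *standard*. A tensor on $\mathcal M$ is *bounded* if, for every $r$, its $C^r$ norms in the standard charts are uniformly bounded. It is $o(1)$ if these norms tend uniformly to zero as $i\to\infty$. Thus $a,b,U$ are bounded, and
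$$\iota_U\,db=o(1). \tag{4}$$

The metric is bounded and uniformly positive in standard charts. Transition maps are isometries between such metrics, so their derivatives of each order are uniformly bounded.

Let $\mathcal G$ be the group generated by the flows of bounded divergence-free vector fields on $\mathcal M$. Each element preserves $\mu$, is isotopic to the identity, and has bounded displacement and bounded derivative. It therefore suffices to prove the following statement.

> $(*)$ After discarding finitely many components of $\mathcal M$, there is $h\in\mathcal G$ with $\inf|b(Dh\,U)|>0$ and $\inf|b(Dh^{-1}U)|>0$.

All constants below are uniform on $\mathcal M$.

### 3.2. Local coordinates and a covering

Consider a family of coordinate balls, each with two chosen coordinate functions $\tau,z$. Call a bounded 1-form $\beta$ *twisted for $\{\tau,z\}$* if the balls carry uniformly bounded vector fields $E,F$ that are annihilated by $\beta$, $d\tau$ and $dz$, and satisfy $d\beta(E,F)=1$.

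**Lemma 3.1.** *After discarding finitely many components, there are $r_0,\delta_0>0$ and a fixed linear change of standard coordinates to $(\tau_1,\dots,\tau_{n-1},u)$, with $U\tau_j=0$, such that the following holds. Every bounded $\beta$ with $\|\beta-b\|_{C^1}\le\delta_0$ is twisted for each $\{\tau_j,u\}$ on the standard balls of radius $r_0$.*

*Proof.* Fix a small $\varepsilon>0$. Let the $\tau_j$ be $y_3$ and the functions $y_3+\varepsilon x$, where $x$ runs through $s$ and the $y_l$ with $l\ne3$. Fix $\tau=\tau_j$. For $x=y_1,y_2,s$, let $e_1,e_2,e_3$ respectively be the constant fields $\partial_x-(\partial\tau/\partial x)\partial_{y_3}$. They are annihilated by $d\tau$ and $du$.

Take $\varepsilon,r_0,\delta_0$ small in terms of $\Lambda$ and $n$, and take $i$ large. By (3), $\beta(e_3)$ is close to $1$, while $\beta(e_1)$ and $\beta(e_2)$ are close to $0$. The fields
$$e_l'=e_l-\frac{\beta(e_l)}{\beta(e_3)}e_3\qquad(l=1,2)$$
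lie in $\ker\beta$. Also $d\beta(e_1',e_2')$ is close to $B_{12}$, hence at least $1/(2\Lambda)$. Take $E=e_1'$ and $F=e_2'/d\beta(e_1',e_2')$. ∎

Choose a maximal separated set in $\mathcal M$, with a fixed separation small enough that the standard balls of radius $r_0/4$ about its points cover $\mathcal M$. By a packing argument, each concentric ball of radius $r_0$ meets a bounded number of the others. We can therefore color these balls with finitely many colors, so that balls of the same color are disjoint. Fix a bounded partition of unity $(\chi_c)$, indexed by the colors, with $\chi_c$ supported in the half-radius balls of color $c$.

The constructions of §3.3 are carried out simultaneously in all balls of one color. There $\{\tau,z\}$ is one of the pairs $\{\tau_j,u\}$, in either order.

### 3.3. Volume-preserving spirals

**Lemma 3.2.** *Let $\beta$ be twisted for $\{\tau,z\}$, let $w$ be a bounded function supported in the half-radius balls, and let $\varepsilon>0$. There are bounded divergence-free fields $V_1,W_1,V_2,W_2$, compactly supported in the balls and annihilated by $\beta$ and $d\tau$, such that*
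$$|d\beta(V_1,W_1)+d\beta(V_2,W_2)-w|\le\varepsilon .$$

*Proof.* For a function $\phi$ and vector fields $X,Y$, put
$$Z(\phi;X,Y)=\operatorname{div}(\phi X)\,Y-\operatorname{div}(\phi Y)\,X+\phi[X,Y].$$
With $X'=\phi X$, this equals $(\operatorname{div}X')Y-(\operatorname{div}Y)X'+[X',Y]$. It is divergence-free, because $\operatorname{div}[X',Y]=X'\operatorname{div}Y-Y\operatorname{div}X'$. Moreover,
$$Z(\psi\phi;X,Y)=\psi Z(\phi;X,Y)+\phi\big((X\psi)Y-(Y\psi)X\big),\qquad\beta(Z(\phi;E,F))=-\phi .$$

Let $R=Z(w;\partial_z,E)$. For a large number $k$, put $\theta_1=kz$, $\theta_2=kz+\pi/2$, and
$$V_l=Z(k^{-1}w\sin\theta_l;\partial_z,E)+Z(k^{-1}\beta(R)\sin\theta_l;E,F).$$
This field is divergence-free. It is annihilated by $d\tau$, since $\partial_z,E,F$ are. Since $Ez=Fz=0$, we have
$$V_l=w\cos\theta_l\,E+k^{-1}\sin\theta_l\,\big(R+Z(\beta(R);E,F)\big).$$
Hence $\beta(V_l)=0$, and $V_l=w\cos\theta_l\,E+O(1/k)$ in $C^0$.

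Let $\chi$ be a bounded cutoff, compactly supported in the balls and equal to $1$ on the half-radius balls. The same construction with $(\chi,F,-E)$ in place of $(w,E,F)$ gives $W_l=\chi\cos\theta_l\,F+O(1/k)$. Then $\sum_l d\beta(V_l,W_l)=w+O(1/k)$. ∎

Given one such pair $(V,W)$ and a number $\nu\ge1$, define the *spiral*
$$X=\nu^{-1/2}\big(\cos(\nu\tau)V+\sin(\nu\tau)W\big).$$
It is bounded and annihilated by $\beta$ and $d\tau$. It is divergence-free because $V\tau=W\tau=0$.

Put $Y=-\sin(\nu\tau)V+\cos(\nu\tau)W$. Then
$$d(\iota_Xd\beta)=\nu^{1/2}d\tau\wedge\iota_Yd\beta+O(\nu^{-1/2}),\qquad d\beta(X,Y)=\nu^{-1/2}d\beta(V,W).$$
Cartan's formula gives
$$L_X\beta=\iota_Xd\beta=O(\nu^{-1/2}),\qquad L_X^2\beta=\iota_Xd(\iota_Xd\beta)=d\beta(V,W)\,d\tau+O(\nu^{-1}). \tag{5}$$
These are $C^0$ estimates, with constants independent of $\nu$.

For bounded 1-forms, write $\beta\rightsquigarrow\beta'$ if for every $\varepsilon>0$ there is $\kappa\in\mathcal G$ with
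$$\|\kappa^*\beta-\beta'\|_{C^0}\le\varepsilon,\qquad\|\kappa^*U-U\|_{C^0}\le\varepsilon .$$
This relation is transitive. Indeed, suppose $\beta\rightsquigarrow\beta'\rightsquigarrow\beta''$. First choose $\kappa_2$ for the second relation. Then choose $\kappa_1$ for the first, with an error small compared with $1/\|D\kappa_2^{\pm1}\|$. The composition $\kappa_1\circ\kappa_2$ has the required properties.

**Lemma 3.3.** *Let $\beta$ be twisted for $\{\tau_j,u\}$, and let $w$ be as in Lemma 3.2. Then $\beta\rightsquigarrow\beta+w\,d\tau_j$.*

*Proof.* Put $\tau=\tau_j$ and $z=u$. Let $\varphi^t$, $0\le t\le1$, be the flow of a spiral. It preserves $\tau$ and moves points by $O(\nu^{-1/2})$.

The first derivatives of $X$ along the level sets of $\tau$ are $O(\nu^{-1/2})$, and $\partial_\tau X=O(\nu^{1/2})$. By Gronwall's inequality, $D\varphi^{\pm t}$ is $I+O(\nu^{-1/2})$ on vectors tangent to the level sets, and its full norm is $O(\nu^{1/2})$. Taylor's formula and (5) give
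$$\begin{aligned}(\varphi^1)^*\beta&=\beta+L_X\beta+\int_0^1(1-t)(\varphi^t)^*L_X^2\beta\,dt\\&=\beta+\tfrac12d\beta(V,W)\,d\tau+O(\nu^{-1/2}).\end{aligned}$$
Since $U\tau=0$, the field $[X,U]$ is $O(\nu^{-1/2})$ and tangent to the level sets. Hence
$$(\varphi^1)^*U=U+\int_0^1(\varphi^t)^*[X,U]\,dt=U+O(\nu^{-1/2}).$$

Apply Lemma 3.2 to $2w$. Let $\varphi_1,\varphi_2$ be the time-one maps of the two resulting spirals, with frequencies $\nu^2$ and $\nu$ respectively. Put $\kappa=\varphi_1\circ\varphi_2$. The errors from $\varphi_1$ are $O(\nu^{-1})$, so they are $O(\nu^{-1/2})$ after pulling back by $\varphi_2$. Also $\varphi_2^*(c\,d\tau)=c\,d\tau+O(\nu^{-1/2})$ for every fixed bounded function $c$. Therefore
$$\kappa^*\beta=\beta+w\,d\tau+O(\varepsilon)+O(\nu^{-1/2}),\qquad\kappa^*U=U+O(\nu^{-1/2}).$$
Choose $\varepsilon$ small, and then $\nu$ large. ∎

**Lemma 3.4.** *There is $\delta_1>0$ such that $b\rightsquigarrow b'$ for every bounded 1-form $b'$ with $b'(U)=0$ and $\|b'-b\|_{C^1}\le\delta_1$.*

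*Proof.* The form $b'-b$ annihilates $U$. On the balls of color $c$ we can therefore write
$$\chi_c(b'-b)=\sum_{j=1}^{n-1}w_{c,j}\,d\tau_j,\qquad \|w_{c,j}\|_{C^1}=O(\delta_1).$$
Add these finitely many terms to $b$, one at a time. If $\delta_1$ is small, every partial sum is bounded and within $\delta_0$ of $b$ in $C^1$. Lemmas 3.1 and 3.3 apply at every step, and transitivity finishes the proof. ∎

### 3.4. Transversality in forward time

For each color $c$, apply Lemma 3.2 with $\beta=b$, $\tau=u$, $z=\tau_1$ and $w=2\chi_c$. This gives finitely many pairs $(V_j,W_j)$, $1\le j\le r$, with
$$\tfrac12\sum_jdb(V_j,W_j)\ge\tfrac34\quad\text{on }\mathcal M.$$
Let $X_j$ be the corresponding spirals, with frequencies $\nu_j$ and flows $\varphi_j^t$. Put $L_j=L_{X_j}$ and $\Phi_t=\varphi_1^t\circ\dots\circ\varphi_r^t$. For fixed frequencies,
$$\Phi_t^*b=b+t\sum_jL_jb+t^2\Big(\tfrac12\sum_jL_j^2b+\sum_{j<l}L_lL_jb\Big)+O(t^3).$$

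Evaluate this on $U$. We have $b(U)=0$. By (4) and (5),
$$\begin{aligned}
(L_jb)(U)&=db(X_j,U)=o(1),\\
(L_j^2b)(U)&=db(V_j,W_j)+O(\nu_j^{-1}),\\
(L_lL_jb)(U)&=X_l\big(db(X_j,U)\big)-db(X_j,[X_l,U])=o(1)+O\big((\nu_l/\nu_j)^{1/2}\big).
\end{aligned}$$
In these three lines, the $O$-constants are independent of the frequencies, and the $o(1)$ terms tend to zero as $i\to\infty$ for fixed frequencies. Fix $\nu_1\gg\nu_2\gg\dots\gg\nu_r\gg1$. Then there is a constant $C'$ such that, for $0<t\le1$,
$$(\Phi_t^*b)(U)\ge\tfrac12t^2-C't^3-o(1).$$

The fields $X_j$ are now fixed and bounded. Hence $\Phi_t^*a-a$ and $\Phi_t^*b-b$ are $O(t)$ in $C^1$. For small $t$, define
$$w_t=\frac{(\Phi_t^*b)(U)}{(\Phi_t^*a)(U)},\qquad b_t=\Phi_t^*b-w_t\,\Phi_t^*a .$$
The form $b_t$ is bounded, annihilates $U$, and satisfies $\|b_t-b\|_{C^1}=O(t)$.

Fix $t>0$ sufficiently small, and then discard finitely many components. We obtain $\|b_t-b\|_{C^1}\le\delta_1$ and
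$$(\Phi_t^*b)(U)\ge t^2/4,\qquad b_t(\Phi_t^*U)=-w_t\le-t^2/8. \tag{6}$$
The equality in (6) follows from $b(U)=0$ and $a(U)=1$.

### 3.5. Transversality in both time directions

By Lemma 3.4, there is $\kappa\in\mathcal G$ with $\kappa^*b$ arbitrarily $C^0$-close to $b_t$ and $\kappa^*U$ arbitrarily $C^0$-close to $U$. Put $h=\Phi_t\circ\kappa^{-1}$. For every $x$,
$$b\big(Dh\,U(\kappa x)\big)=(\Phi_t^*b)(\kappa^*U)(x),\qquad b\big(Dh^{-1}U(\Phi_tx)\big)=(\kappa^*b)(\Phi_t^*U)(x).$$
By (6), for a suitable $\kappa$ the first quantity is at least $t^2/8$, and the second is at most $-t^2/16$. This proves $(*)$ and Proposition 2.1. ∎

## 4. Existence of the pairs of forms

We verify the hypothesis of Theorem 2.3 in each case of Theorem A. We keep the notation $H,A,B$ of Definition 2.2.

### 4.1. Products of 3-manifolds

**Lemma 4.1.** *Let $\alpha,\sigma$ be pointwise independent. Suppose that $H$ has a rank-four subbundle $G$ such that, at every point, $B|_G$ has rank two and $A$ is nonzero on the plane $\ker(B|_G)$. Then there is $\Lambda$ such that $(\alpha,\sigma)$ is a $(\Lambda,\eta)$-pair for all $\eta>0$.*

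*Proof.* Fix a metric $q^0$ on $H$. For $T\ge1$, let $q=q^0|_G\oplus T^2q^0|_{G^\perp}$. The norms $|A|_q$ and $|B|_q$ are bounded above independently of $T$. The norms of $B|_G$ and of $A|_{\ker(B|_G)}$ do not depend on $T$, and have positive minima. For a unit vector $v\in\ker(B|_G)$ we have $|B(v,\cdot)|_q=O(1/T)$. Take $T$ large. ∎

Every closed orientable 3-manifold has a contact form [Ma]. On a product of two of them, let $\alpha$ and $\sigma$ be the pullbacks of contact forms on the two factors. Lemma 4.1 applies with $G=H$. This proves case 3.

### 4.2. Seven vector fields, including $S^7$

We use Gromov's convex integration theorem ([Gr], [EM, Theorem 18.4.1]). Let $\mathcal R$ be an open set of 1-jets of sections of a vector bundle. A *principal subspace* is obtained by fixing a jet and a nonzero covector $\xi$, and adding $\xi\otimes\zeta$ to the derivative, where $\zeta$ ranges over the fiber. The set $\mathcal R$ is *ample* if, for each principal subspace, every path component of its intersection with $\mathcal R$ has convex hull equal to that subspace. Empty intersections are allowed. The theorem states that if $\mathcal R$ is ample, then every section of $\mathcal R$ is homotopic, through sections of $\mathcal R$, to the 1-jet of a genuine section.

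Let $E\subset TM$ be a trivial subbundle of rank seven, and let $e^1,\dots,e^7$ be 1-forms restricting to a coframe of $E$. Put $\alpha_0=e^7$ and $E'=E\cap\ker\alpha_0$.

**Step 1: the form $\sigma$.** Consider the open condition
$$(\sigma\wedge d\sigma\wedge d\sigma)|_{E'}\ne0 .$$
We check that it is ample, following McDuff's argument for even contact structures [McD].

In a principal subspace, the value of $\sigma$ is fixed and $d\sigma$ varies by $\xi\wedge\zeta$. We may assume that $\sigma|_{E'}\neq0$, so that $F=E'\cap\ker\sigma$ has dimension five. The condition says that $d\sigma|_F$ has rank four. If $\xi|_F=0$, this does not depend on $\zeta$.

Otherwise, choose a complement to $F_0=F\cap\ker\xi$ in $F$, and write $d\sigma|_F=B_0+\xi\wedge\zeta_0$. Here $B_0\in\Lambda^2F_0^*$ is fixed and $\zeta_0\in F_0^*$ is arbitrary. The square of this form is $B_0^2+2B_0\wedge\xi\wedge\zeta_0$. There are three cases:

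- if $B_0$ has rank four, the square never vanishes;
- if $B_0=0$, it always vanishes;
- if $B_0$ has rank two, it vanishes on a subspace of codimension two.

So the condition is ample.

The 1-form $e^6$, with formal differential $e^1\wedge e^2+e^3\wedge e^4$, gives a section of this relation. Gromov's theorem provides a genuine solution $\sigma$ homotopic to it. Along the homotopy, $F$ and the kernel line of the 2-form on $F$ vary continuously as vector bundles. Hence the kernel of $d\sigma|_F$ is spanned by a nowhere zero vector field $k$, and $F/\mathbb Rk$ is trivial. Choose 1-forms $\zeta_1,\dots,\zeta_4$ on $M$ that annihilate $k$ and induce a coframe of $F/\mathbb Rk$.

**Step 2: the form $\alpha$.** There is a map $(\tau_1,\tau_2):M\to\mathbb R^2$ with $(k\tau_1,k\tau_2)\ne(0,0)$ everywhere. Indeed, this condition has a formal solution because $k$ has no zeros. It is ample, because it meets each principal plane in the empty set, the whole plane, or the complement of a point.

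For constants $R,\nu>0$, put
$$\alpha=\alpha_0+\frac R\nu\big(\sin(\nu\tau_1)\zeta_1-\cos(\nu\tau_1)\zeta_2+\sin(\nu\tau_2)\zeta_3-\cos(\nu\tau_2)\zeta_4\big).$$
Then
$$\begin{aligned}\iota_kd\alpha=\iota_kd\alpha_0&+R\,(k\tau_1)\big(\cos(\nu\tau_1)\zeta_1+\sin(\nu\tau_1)\zeta_2\big)\\&+R\,(k\tau_2)\big(\cos(\nu\tau_2)\zeta_3+\sin(\nu\tau_2)\zeta_4\big)+O(R/\nu).\end{aligned}$$
Fix $R$ so large that $\iota_kd\alpha$ has norm at least $1$ on $F$, at every point and for all large $\nu$.

As $\nu\to\infty$, the form $\alpha$ converges uniformly to $\alpha_0$, while $d\alpha$ stays bounded. Therefore $F_\nu=E\cap\ker\alpha\cap\ker\sigma$ converges uniformly to $F$. For large $\nu$, the form $d\sigma|_{F_\nu}$ has rank four, and its kernel is spanned by a smooth field $k_\nu$ converging uniformly to $k$. Since $d\alpha$ stays bounded, $d\alpha(k_\nu,\cdot)$ is nowhere zero on $F_\nu$ for large $\nu$. Fix such a $\nu$.

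**Step 3: the bundle $G$.** Choose a smooth section $v$ of $F_\nu$ with $d\alpha(k_\nu,v)=1$. It is nowhere proportional to $k_\nu$, so
$$G=\{w\in F_\nu:\ d\sigma(v,w)=0\}$$
is a rank-four subbundle of $H$. It contains $k_\nu$ and $v$, and both lie in $\ker(B|_G)$. A 2-form of rank four cannot vanish on a hyperplane, so $B|_G$ has rank exactly two. Lemma 4.1 applies, which proves case 2.

### 4.3. Two vector fields in dimension at least 11

Now $m=n-2\ge9$. In this case $H$ need not have any suitable subbundle, and we use the full freedom of Definition 2.2. Fix a Riemannian metric on $M$.

By hypothesis, $M$ has a coorientable hyperplane field with a nowhere zero section. Thurston [Th, Theorem 1] proved that every hyperplane field on a closed manifold is homotopic to the tangent field of a smooth foliation. Homotopic subbundles are isomorphic, as are their normal bundles. So there are 1-forms $\sigma_0,\omega,\alpha$ with
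$$d\sigma_0=\omega\wedge\sigma_0,\qquad\alpha\wedge\sigma_0\ne0\ \text{ everywhere}.$$

Given functions $\phi_1,\psi_1,\phi_2,\psi_2$, put $\xi_j=d\phi_j-\phi_j\omega$. On $H_0=\ker\alpha\cap\ker\sigma_0$, consider
$$A_0=d\alpha|_{H_0},\qquad B_j=(\xi_j\wedge d\psi_j)|_{H_0}.$$
Let $N(x)\subset H_0(x)$ be the common kernel of the four covectors $\xi_1,d\psi_1,\xi_2,d\psi_2$.

**Step 1: general position.** After a small perturbation of $\alpha$ and a generic choice of the four functions, the following hold at every point.

- **(G1)** The four covectors span a space of dimension at least three in $H_0^*$.
- **(G2)** If $B_1\ne0$, then $A_0$ is nonzero on $\ker B_1$.
- **(G3)** If $B_1=0$, so that $\dim N=m-3$ by (G1), then $A_0|_N$ has rank at least four.

To see this, fix the values of $\alpha$ and of the four functions at a point. Their first derivatives then determine $A_0$ and the four covectors by a surjective affine map onto $\Lambda^2H_0^*\oplus(H_0^*)^4$.

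The 2-forms of rank at most two on $\mathbb R^d$ have codimension $\binom{d-2}2$. So the jets violating (G1), those violating (G2), and those satisfying (G1) but violating (G3) form finite unions of submanifolds, of codimensions at least
$$2(m-2),\qquad\binom{m-2}2,\qquad(m-1)+\binom{m-5}2$$
respectively. For $m\ge9$, all three numbers exceed $m+2=n$. By Thom's jet transversality theorem, generic 1-jets avoid these sets.

**Step 2: an approximate kernel.** For $\varepsilon>0$, put $B^\varepsilon=B_1+\varepsilon B_2$. If $B^\varepsilon$ vanished at a point, the four covectors would span at most two dimensions there. So $B^\varepsilon$ is nowhere zero, by (G1).

Let $\Sigma=\{B_1=0\}$. We claim that the norm of $A_0|_{N(x)}$ has a positive lower bound on some open neighborhood $O$ of $\Sigma$. If not, there are points $x_l\to x\in\Sigma$ along which it tends to zero. Choose $(m-4)$-dimensional subspaces of $N(x_l)$. A subsequence converges to a hyperplane of $N(x)$ on which $A_0$ vanishes. Then $A_0|_{N(x)}$ has rank at most two, contrary to (G3). This proves the claim. Note that $N(x)\subset\ker B^\varepsilon$ for every $\varepsilon$.

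On the compact set $M\setminus O$, the norm of $B_1$ is bounded below and $\ker B_1$ is a continuous bundle. By (G2), the norm of $A_0|_{\ker B_1}$ is bounded below there. For unit vectors $v\in\ker B_1$ we have $|B^\varepsilon(v,\cdot)|=O(\varepsilon)$.

Together, these facts give a constant $c>0$ with the following property. For every $\eta>0$ there is $\varepsilon>0$ such that each fiber of $H_0$ contains unit vectors $v,w$ with
$$A_0(v,w)\ge c,\qquad|B^\varepsilon(v,\cdot)|,\ |B^\varepsilon(w,\cdot)|\le\tfrac12\eta\,|B^\varepsilon|. \tag{7}$$

**Step 3: the form $\sigma$.** Fix $\eta$ and the corresponding $\varepsilon$. For $\delta>0$, put
$$\sigma_\delta=\sigma_0+\delta(\phi_1\,d\psi_1+\varepsilon\phi_2\,d\psi_2).$$
On $\ker\sigma_\delta$ we have $\sigma_0=-\delta(\phi_1d\psi_1+\varepsilon\phi_2d\psi_2)$. Substituting this into $d\sigma_0=\omega\wedge\sigma_0$ gives
$$d\sigma_\delta=\delta(\xi_1\wedge d\psi_1+\varepsilon\,\xi_2\wedge d\psi_2)\qquad\text{on }\ker\sigma_\delta .$$

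As $\delta\to0$, the bundle $H_\delta=\ker\alpha\cap\ker\sigma_\delta$ converges uniformly to $H_0$. So for small $\delta$, the form $d\sigma_\delta|_{H_\delta}$ is nowhere zero, and (7) holds for $d\alpha$ and $d\sigma_\delta$ on $H_\delta$, with $c/2$ and $\eta$ in place of $c$ and $\eta/2$.

Let $\sigma$ be $\sigma_\delta$ divided by the Hilbert–Schmidt norm of $d\sigma_\delta|_{H_\delta}$, which is a smooth positive function. This leaves $H_\delta$ unchanged, and divides the restricted differential by the same function. Hence $B=d\sigma|_{H_\delta}$ satisfies $m^{-1/2}\le|B|\le1$.

With the metric induced on $H_\delta$, the pair $(\alpha,\sigma)$ is thus a $(\Lambda,\eta)$-pair, where
$$\Lambda=\max\{\|d\alpha\|_{C^0},\ 2/c,\ \sqrt m\}$$
does not depend on $\eta$. This proves case 1 and completes the proof of Theorem A. ∎
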